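\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\gD}{\Delta}
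\newcommand{\End}{\mathrm{End}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Qcm}{\mathbf{Q}^{\mathrm{cm}}}
\newcommand{\wt}{\widetilde}
\newcommand{\dto}{\dashrightarrow}

\title[Algebraic approximations in maximal Albanese dimension]{Algebraic approximations of compact Kähler manifolds of maximal Albanese dimension: a complete criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Kodaira problem for compact Kähler manifolds of maximal Albanese dimension, a class which contains counterexamples of Voisin in every dimension $\ge 4$. Such a manifold has arbitrarily small projective deformations if and only if it is deformation equivalent to a projective manifold. This happens exactly when its Albanese torus, together with finitely many subtori attached to the ramification of the Albanese map, deforms to an abelian variety. More generally, the largest algebraic dimension in the deformation class is attained arbitrarily close to every member. We also show that the answer is not determined by the underlying differentiable manifold.
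\end{abstract}

\maketitle

\section{Introduction}

A compact Kähler manifold has an \emph{algebraic approximation} if it has arbitrarily small deformations which are projective. A weaker requirement is that some chain of deformations, of any size, joins it to a projective manifold. Neither property holds for all compact Kähler manifolds, so the Kodaira problem now takes the following form.

\begin{prob}[Kodaira problem]\label{prob-Kod}
Which compact Kähler manifolds have an algebraic approximation? Which ones are deformation equivalent to a projective manifold?
\end{prob}

Algebraic approximations always exist in dimension $2$, by Kodaira~\cite{Kod} (see also~\cite{Buc}). They exist in dimension $3$ by the work of Lin~\cite{Lin01,Lin3}, following Graf~\cite{Gra}. In higher dimension they are known for smooth torus fibrations over a projective base~\cite{Cla}, in algebraic codimension one~\cite{Lin1}, and for $K$-trivial varieties~\cite{BGL}. Recently Hacon and Wang~\cite{HW} proved that they exist for all minimal Kähler varieties, as Peternell had conjectured.

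The property is however destroyed by blowing up. Voisin~\cite{Voi} blew up suitable configurations of subtori in a complex torus and obtained, in every dimension $\ge 4$, manifolds which are not homotopy equivalent to projective ones. Further counterexamples are found in~\cite{Ogu,VoiBir}. Thus the results on minimal models do not answer Problem~\ref{prob-Kod} for a given manifold. To our knowledge, no necessary and sufficient criterion has been published even for manifolds bimeromorphic to a torus.

In this article we answer both questions of Problem~\ref{prob-Kod} for manifolds $X$ of \emph{maximal Albanese dimension}, namely those whose Albanese map $f : X \to A$ is generically finite onto its image. The answer involves the following subtori of $A$. A \emph{ramification divisor} is a prime divisor of $X$ along which $df$ is not injective. Let $\fD(X)$ be the finite set consisting of these divisors and of $X$ itself. To each $E \in \fD(X)$ we attach two subtori $S_E \subset B_E$ of $A$:
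\begin{itemize}
\item $B_E$ is the smallest subtorus having a translate which contains $f(E)$;
\item $S_E$ is the subtorus whose Lie algebra consists of the constant vector fields on $A$ which lift holomorphically to $X$ near a general point of $E$.
\end{itemize}
The existence of $S_E$ is part of Proposition~\ref{pro-subtori}.

\begin{thm}\label{thm-main}
Let $X$ be a compact Kähler manifold of maximal Albanese dimension. The following are equivalent.
\begin{enumerate}[i)]
\item $X$ has an algebraic approximation.
\item $X$ is deformation equivalent to a projective manifold, or just to a Moishezon manifold.
\item The torus $A$ can be deformed to an abelian variety in such a way that all the $B_E$ and $S_E$ remain complex subtori.
\end{enumerate}
\end{thm}

The intermediate manifolds in ii) are not assumed to be Kähler. The theorem says that in this class, a configuration of subtori as in Voisin's construction is the only source of counterexamples. It is a special case of the next statement, which also tells how close to algebraic a counterexample can be made. We write $a(\cdot)$ for the algebraic dimension.

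\begin{thm}\label{thm-dim}
Let $X$ be a compact complex manifold having a finite étale cover of maximal Albanese dimension. Let $a_{\max}$ be the largest algebraic dimension of a manifold deformation equivalent to $X$. Then the points parameterizing manifolds of algebraic dimension $a_{\max}$ are dense in the Kuranishi space of $X$. If $X$ itself has maximal Albanese dimension, then
$$a_{\max} = \dim X - \dim A + \max a(A'),$$
where $A'$ runs over the deformations of $A$ along which all the $B_E$ and $S_E$ remain complex subtori.
\end{thm}

In particular, when $X$ is Kähler, projective manifolds are either dense in its Kuranishi space or absent from its whole deformation class.

Condition iii) is a problem in linear algebra over $\bQ$, and it is closely related to a number field. Let $R(X)$ be the algebra of endomorphisms of $H_1(A,\bQ)$ which preserve the homology of all the $B_E$ and $S_E$. Let $M_1,\dots,M_r$ be the composition factors of the $R(X)$-module $H_1(A,\bQ)$. Each $M_k\otimes\bR$ inherits a complex structure from $A$. Let $F(X) \subset \bC$ be the field generated by the complex traces on $M_k \otimes \bR$ of the central elements of $\End_{R(X)}(M_k)$, for all $k$. This is the analogue of Shimura's reflex field.

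\begin{pro}\label{pro-reflex}
If the conditions of Theorem~\ref{thm-main} hold, then $F(X)$ is a totally real field or a CM field. The converse is true when the division algebras $\End_{R(X)}(M_k)$ are commutative.
\end{pro}

We give two applications. The second shows that the first is sharp, and that Theorem~\ref{thm-main} has no version depending only on the topology of $X$.

\begin{cor}\label{cor-three}
A compact Kähler manifold of maximal Albanese dimension with at most three ramification divisors has an algebraic approximation.
\end{cor}

\begin{cor}\label{cor-diffeo}
There is a blow-up of a $5$-dimensional torus along four disjoint translated subtori which is diffeomorphic to a projective manifold, but is not deformation equivalent to any Moishezon manifold.
\end{cor}

Our methods use the translations of $A$ in an essential way. They say nothing about modifications of hyperkähler manifolds, for instance, and we leave the following question open.

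\begin{que}
Are conditions i) and ii) of Theorem~\ref{thm-main} equivalent for every compact Kähler manifold of non-negative Kodaira dimension?
\end{que}

Our starting point is the method of~\cite{Lin01}, where a threefold is deformed by deforming a simpler model trivially near the locus to be modified. In higher dimension this locus is not algebraic and must itself be deformed. We therefore reglue $X$ over small balls of $A$ by means of translations, as in the constructions for torus fibrations in~\cite{Kod,Cla}. By Hartogs' theorem only divisors obstruct this regluing, which is why the subtori $S_E$ appear. The main point in the implication ii) $\Rightarrow$ iii) is that translations in non-algebraic directions continue to lift when $X$ is deformed. We prove this by integrating the obstruction along periodic orbits.

The plan is as follows. Section~\ref{sec-def} fixes the terminology and treats the linear algebra. In Section~\ref{sec-subtori} we construct the subtori $S_E$ and show that $B_E/S_E$ is an abelian variety. The regluing is carried out in Section~\ref{sec-glue}, and Section~\ref{sec-fam} studies the subtori in a family. The results stated above are proved in Section~\ref{sec-concl}, where we also compare condition iii) with Voisin's cohomological obstruction.

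\section{Deformations}\label{sec-def}

\subsection{Terminologies}

Manifolds are connected. A \emph{deformation} of a compact complex manifold is a smooth proper holomorphic map, over a connected base, having it as a fiber. \emph{Deformation equivalence} is the equivalence relation generated by deformations. It is already generated by deformations over discs. If a finite group $G$ acts on the manifold, a deformation is \emph{$G$-equivariant} when the action extends to the total space and preserves each fiber. The \emph{algebraic codimension} of a compact complex variety $Z$ is $c(Z) := \dim Z - a(Z)$.

We regard a complex torus up to isogeny as a pair $(M,J)$, where $M$ is a finite-dimensional $\bQ$-vector space and $J$ is a complex structure on $M_\bR$. Subtori correspond to subspaces $B \subset M$ such that $B_\bR$ is $J$-stable. We use the same letter for the subtorus and the subspace, so that $B_\bR$ is the Lie algebra of $B$. A torus is \emph{algebraic} if it is an abelian variety, and \emph{semisimple} if it is isogenous to a product of simple tori.

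Every torus $B$ has a smallest subtorus $B^\flat$ such that $B/B^\flat$ is algebraic, and $c(B) = \dim B^\flat$. Let $d(B)$ be the sum of the dimensions of the non-algebraic terms in a Jordan--Hölder series of $B$. The function $d$ is additive in exact sequences. We have $c(B) \ge d(B)$, with equality if $B$ is semisimple.

We say that a compact complex manifold has \emph{maximal Albanese dimension} if it has a holomorphic map to a torus which is generically finite onto its image. By Stein factorization such a manifold is in the Fujiki class $\mathcal{C}$. So it has a Hodge decomposition and an Albanese map, and the definition agrees with that of the introduction.

\subsection{Albanese maps in families}

The following lemma is essentially due to Catanese~\cite[Section 2]{Cat}.

\begin{lem}\label{lem-Alb}
Let $\cX \to \gD$ be a deformation over a disc. If one fiber has maximal Albanese dimension, then all fibers do. Locally on $\gD$, their Albanese maps form a holomorphic map from $\cX$ to a family of tori.
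\end{lem}

\begin{proof}
Let $n$ be the dimension and $2q$ the first Betti number of the fibers. Let $\Omega$ be the set of $t$ such that $X_t$ has $q$ independent closed holomorphic $1$-forms. It is non-empty, and it is closed by Montel's theorem.

Let $t \in \Omega$. Since pluriharmonic functions on $X_t$ are constant, these forms and their conjugates give a basis of $H^1(X_t,\bC)$. Integrating them, we get a holomorphic map from $X_t$ to a torus which is an isomorphism on $H^1$. The cup product $\bigwedge^{2n} H^1 \to H^{2n}$ is non-zero for one fiber, hence for all, so this map is generically finite onto its image. Thus $X_t$ has maximal Albanese dimension. Its Frölicher spectral sequence degenerates, so the same holds for nearby fibers and the Hodge numbers are locally constant. Hence a basis of $H^0(X_t,\Omega^1)$ extends to a basis of closed relative $1$-forms. This shows that $\Omega$ is open, and integration from a local section gives the last assertion.
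\end{proof}

\subsection{Deformations of tori inside a rational algebra}

Let $(V,J)$ be a torus and let $R \subset \End_\bQ(V)$ be a unital subalgebra such that $J \in R_\bR$. Modules are always finite-dimensional. The element $J$ turns every $R$-module into a torus. We set
$$c(R,J) := \min \left\{ c(V, gJg^{-1}) \mid g \in R_\bR^\times \right\}.$$
If $J' \in R_\bR$ is a complex structure close to $J$, then $g = (1-J'J)/2$ is invertible and $gJ = J'g$. So $c(R,J)$ is constant along connected families of complex structures in $R_\bR$.

Let $R_J \subset R$ be the smallest unital $\bQ$-subalgebra whose real span contains $J$, and let $\fr$ be its radical. Neither depends on $R$. The $R_J$-submodules of $V$ are exactly the subtori. Let $\fb = \fb(R,J) \subset R$ be the two-sided ideal of elements which annihilate every $R$-module all of whose composition factors are algebraic.

\begin{lem}\label{lem-ideal}
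\hfill
\begin{enumerate}[i)]
\item If $S \subset B \subset V$ are $R$-submodules and $B/S$ is algebraic, then $\fb B \subset S$ and $\fr B \subset S$.
\item We have $\fb^2 = \fb$. For any $R$-module $B$, each non-zero quotient module of $\fb B$ is a torus of dimension at least $2$.
\end{enumerate}
\end{lem}

\begin{proof}
In i), the first inclusion holds by definition. The second holds because $B/S$ is a semisimple $R_J$-module, by Poincaré's reducibility theorem.

The module $R/\fb$ embeds in a finite sum of modules with algebraic composition factors. So every $R/\fb$-module has algebraic composition factors. This then holds for $R/\fb^2$, which is an extension of two such modules. Therefore $\fb$ annihilates $R/\fb^2$, that is, $\fb = \fb^2$. A non-zero quotient $M$ of $\fb B$ thus satisfies $\fb M = M$. It is not algebraic, so it is not an elliptic curve.
\end{proof}

Let $M_1,\dots,M_r$ be the distinct composition factors of the $R$-module $V$, with multiplicities $m_1,\dots,m_r$. Let $d_k$ be the minimum of $d(M_k, gJg^{-1})$ for $g \in R_\bR^\times$.

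\begin{pro}\label{pro-lin}
We have $c(R,J) = \sum_k m_k d_k$. Moreover, there are elements $g \in (1+\fb_\bR)(1+\fr_\bR)$ arbitrarily close to $1$ such that $c(V,gJg^{-1}) = c(R,J)$.
\end{pro}

\begin{proof}
The additivity of $d$ gives $c(R,J) \ge \sum m_k d_k$. So it suffices to find $g$ as in the statement with $c(V,gJg^{-1}) = \sum m_kd_k$. We use the Wedderburn--Malcev theorem: a finite-dimensional algebra in characteristic $0$ is the direct sum of its radical and a semisimple subalgebra, and every semisimple subalgebra can be conjugated into the latter by an element of $1 + (\text{radical})$.

We first make the torus semisimple. Write $R_J = L' \oplus \fr$ with $L'$ semisimple. As $\bR[J] \simeq \bC$, there is $u \in 1+\fr_\bR$ such that $J_1 := uJu^{-1}$ lies in $L'_\bR$. Choose $u_0 \in 1+\fr$ close to $u$, and replace $L'$ by $u_0^{-1}L'u_0$ and $u$ by $u_0^{-1}u$. Now $u$ is as close to $1$ as we wish. As an $L'$-module, $V$ is the direct sum of its $R_J$-composition factors, and $u$ acts trivially on these. Hence $(V,J_1)$ is semisimple and has the same simple factors as $(V,J)$.

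Next write $R = L \oplus \mathrm{rad}(R)$, where $L = \prod L_k$ is semisimple and contains $L'$, and $L_k$ is the simple factor acting non-trivially on $M_k$. Denote by $1_k$ the unit of $L_k$. Then $J_1 \in L_\bR$, and $V \simeq \bigoplus M_k^{m_k}$ as an $L$-module.

If $(M_k,J)$ is algebraic, then $J_1 = J$ on $M_k$ by Lemma~\ref{lem-ideal}, and we put $g_k = 1_k$. Otherwise $1_k$ annihilates every module with algebraic composition factors, so $L_k \subset \fb$. In this case choose $g_k \in L_{k,\bR}^\times$ such that $d(M_k, g_kJ_1g_k^{-1}) = d_k$. By the previous paragraph, applied to the algebra $L_k$ acting on $M_k$, we may assume that this torus is semisimple. Multiplying $g_k$ on the left by an element of $L_k^\times$ does not change its isogeny class. Since $L_k^\times$ is dense in $L_{k,\bR}^\times$, we may take $g_k$ arbitrarily close to $1_k$.

Then $\sum g_k \in 1 + \fb_\bR$. For $g := (\sum g_k)u$, the torus $(V,gJg^{-1})$ is semisimple and has $d = \sum m_kd_k$, as required.
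\end{proof}

\begin{cor}\label{cor-compare}
Let $R' \subset \End_\bQ(V)$ be another unital subalgebra with $J \in R'_\bR$. If $\fb(R,J) \subset R'$, then $c(R',J) \le c(R,J)$.
\end{cor}

\begin{proof}
Since $\fr \subset R_J \subset R'$, the elements $g$ of Proposition~\ref{pro-lin} lie in $R'_\bR$.
\end{proof}

\section{Subtori attached to the Albanese map}\label{sec-subtori}

In this section $X$ has maximal Albanese dimension and $f : X \to A$ is its Albanese map. We write $A = V_\bR/\Lambda$, where $V = H_1(A,\bQ)$ and $V_\bR$ has the complex structure $J$.

\subsection{Lifting vector fields}

Let $N$ be the cokernel of the injective map of sheaves $df : T_X \to f^*T_A$. A vector $v \in V_\bR$ defines a section $[v]$ of $N$. This section vanishes on an open set precisely when $v$ lifts there to a holomorphic vector field $\tilde v$. Since $f$ is generically an immersion, lifts are unique and commute with each other.

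The sheaf $N$ is locally free where $df$ is injective, and lifts extend across subsets of codimension $2$ by Hartogs' theorem. So $\Supp [v]$ is a union of members of $\fD(X)$. For $E \in \fD(X)$, define the complex subspace
$$\fs_E := \{ v \in V_\bR \mid E \not\subset \Supp[v] \}.$$
For an open set $U \subset X$, we obtain:
\begin{equation}\label{eq-lift}
v \text{ lifts on } U \iff v \in \fs_E \text{ for every } E \in \fD(X) \text{ which meets } U.
\end{equation}

We also note that $B_E$ is the image of $H_1(\wt E,\bQ) \to V$, where $\wt E$ is a desingularization of $E$. Indeed this image is a subtorus by Hodge theory, and a holomorphic map from $\wt E$ to a torus is constant if it vanishes on $H_1$.

\subsection{Invariance of subvarieties}

We use the following theorem of Ueno~\cite[Theorem 10.9]{Uen}. Let $Y$ be an irreducible subvariety of a torus, and let $S$ be the identity component of its stabilizer. Then $Y/S$ is projective, and lies in a translate of an abelian subvariety. Equivalently, if $B$ is the smallest subtorus with a translate containing $Y$, then $Y$ is invariant under $B^\flat$. We need a version with parameters.

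\begin{lem}\label{lem-Ueno}
Let $P$ be a projective variety and let $Z \subset A \times P$ be an irreducible subvariety. Let $B$ be the smallest subtorus with a translate containing the image of $Z$ in $A$. Then $Z$ is invariant under $B^\flat$.
\end{lem}

\begin{proof}
We may assume that $Z \to P$ is surjective. Choose a generically finite dominant rational map $P \dto (\bP^1)^m$ and an elliptic curve $C \to \bP^1$. Resolving a component of the fiber product, we get a projective manifold $P'$ with generically finite surjections onto $P$ and onto $C^m$. Let $Z' \subset A \times P'$ be a component of the preimage of $Z$ which dominates $Z$, and let $Z''$ be its image in $A \times C^m$.

Let $B''$ be the smallest subtorus with a translate containing $Z''$. It surjects onto $B$. The subtorus $B''^\flat$ maps to $0$ in $C^m$, so it lies in $B \times \{0\}$. As $B/B''^\flat$ is a quotient of $B''/B''^\flat$, we have $B^\flat \subset B''^\flat$. By Ueno's theorem $Z''$ is $B^\flat$-invariant.

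The irreducible variety $B^\flat + Z'$ dominates $P'$, so it maps generically finitely onto $B^\flat + Z'' = Z''$. It therefore has the same dimension as $Z'$, and equals $Z'$. Hence $Z$ is invariant.
\end{proof}

\begin{cor}\label{cor-codim}
We have $c(X) = c(A)$.
\end{cor}

\begin{proof}
The variety $Y := f(X)$ is $A^\flat$-invariant and $Y/A^\flat$ is projective. By Lemma~\ref{lem-Ueno} applied to graphs, every meromorphic function on $Y$ is $A^\flat$-invariant. So $a(X) = a(Y) = \dim X - \dim A^\flat$.
\end{proof}

\begin{pro}\label{pro-subtori}
For each $E \in \fD(X)$, the space $\fs_E$ is the Lie algebra of a subtorus $S_E \subset B_E$, and $B_E/S_E$ is algebraic.
\end{pro}

\begin{proof}
Let $Y = f(X)$. The space $\fs_X$ consists of the constant vector fields tangent to $Y$, and $B_X = A$. So for $E = X$ the statement is Ueno's theorem.

Let $E$ be a ramification divisor and put $B := B_E$. If $v \in \fs_E$, the local flow of $\tilde v$ covers translations, so it preserves the locus where $df$ is not injective. Thus $\tilde v$ is tangent to $E$, and $\fs_E \subset B_\bR \cap \fs_X$. Moreover $B^\flat \subset S_X$, because $A/S_X$ is algebraic. Let $S \subset B \cap S_X$ be the smallest subtorus containing $B^\flat$ and $\exp(\fs_E)$. Then $B/S$ is algebraic, and it remains to show that $S_\bR \subset \fs_E$.

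We extract $E$ by blowing up its successive centers, following Zariski (\emph{cf.}~\cite[Lemma 2.45]{KM}). Let $Y_0 \to Y$ be the pullback of a projective resolution of $Y/S_X$. Assume that $Y_i \to Y$ has been constructed as the pullback of a sequence of blow-ups $\bar Y_i \to Y/S$. The meromorphic map $f_i : X \dto Y_i$ is holomorphic at a general point of $E$. Let $Z_i \subset Y_i$ be the image of $E$, and assume that $Y_i$ is smooth at a general point of $Z_i$.

We claim that $Z_i$ is $S$-invariant. We have $Y_i \subset A \times \bar Y_i$, with $S$ acting on the first factor. The image of $Z_i$ in $\bar Y_i$ lies over a translate of the abelian variety $B/S$, so it is projective. The image of $Z_i$ in $A$ is $f(E)$. By Lemma~\ref{lem-Ueno}, $Z_i$ is $B^\flat$-invariant. For $v \in \fs_E$, the vector field induced by $v$ on $Y_i$ is the image of $\tilde v$ under $df_i$, so it is tangent to $Z_i$. The stabilizer of $Z_i$ in $S$ is therefore a closed complex subgroup containing $B^\flat$ and $\exp(\fs_E)$. This proves the claim.

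If $Z_i$ has codimension at least $2$, let $Y_{i+1}$ be the blow-up of $Y_i$ along $Z_i$. It satisfies our assumptions, because $Z_i$ is $S$-invariant and $Z_{i+1}$ dominates $Z_i$. Since the Jacobian of the blow-up vanishes along $Z_{i+1}$, the Jacobian of $f_{i+1}$ vanishes along $E$ to a strictly smaller order than that of $f_i$. So the process stops, and some $Z_i$ is a divisor.

Near a general point of $E$, the map $f_i$ then has the form $(z_1,\dots,z_n) \mapsto (z_1^e,z_2,\dots,z_n)$, where $Z_i$ is the first coordinate hyperplane. Every vector field tangent to $Z_i$ lifts under this map. In particular every $v \in S_\bR$ lifts.
\end{proof}

\section{Equivariant deformations by regluing}\label{sec-glue}

We keep the notation of Section~\ref{sec-subtori}, and let a finite group $G$ act on $X$. It acts on $A$ by affine maps, and linearly on $V$. Define
\begin{align*}
R(X,G) &:= \{ u \in \End_G(V) \mid uB_E \subset B_E \text{ and } uS_E \subset S_E \text{ for all } E \in \fD(X)\},\\
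\fm &:= \{ u \in \End_G(V) \mid uB_E \subset S_E \text{ for all } E \in \fD(X)\}.
\end{align*}
Then $J \in R(X,G)_\bR$, and $\fm$ is a two-sided ideal of $R(X,G)$. Left multiplication by $J$ makes $\fm_\bR$ a complex vector space. By Lemma~\ref{lem-ideal} and Proposition~\ref{pro-subtori},
\begin{equation}\label{eq-inm}
\fb(R(X,G),J) \subset \fm \quad \text{and} \quad \fr \subset \fm.
\end{equation}

\begin{pro}\label{pro-glue}
There is a $G$-equivariant deformation of $X$ over a neighborhood $\gD$ of $0$ in $\fm_\bR$ such that, for each $\mu \in \gD$, the Albanese torus of the fiber $X_\mu$ is
$$A_\mu := (V_\bR,J)/(1+\mu)\Lambda.$$
\end{pro}

\begin{proof}
Fix a $G$-invariant flat Kähler metric on $A$. For nearby points $x,y \in A$, write $y-x \in V_\bR$ for the short vector joining them. Each $x \in A$ is the center of arbitrarily small balls $U$ with the following property, for all $E \in \fD(X)$:
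$$y \in f(E) \cap U \implies y - x \in B_{E,\bR}.$$
Indeed, if $x \notin f(E)$ we take $U$ disjoint from $f(E)$, and otherwise $f(E) \subset x+B_E$. Choose a finite $G$-invariant family of such balls $U_i$, with centers $x_i$, such that the concentric balls $U_i'$ of half the radius cover $A$. Let $\varepsilon$ be the smallest radius of the $U'_i$. Choose a $G$-invariant partition of unity $(\chi_i)$ with $\Supp\,\chi_i \subset U_i'$.

On $U_i \cap U_k$ the vector $c_{ik} := (y-x_i)-(y-x_k)$ does not depend on $y$. If $E$ meets $f^{-1}(U_i \cap U_k)$, then $c_{ik} \in B_{E,\bR}$, so $\mu(c_{ik}) \in \fs_E$ for all $\mu \in \fm_\bR$. By~\eqref{eq-lift}, the vector $\mu(c_{ik})$ lifts on $f^{-1}(U_i \cap U_k)$.

For $y$ in the closure of $U_i'$, put $w_i(y) := \sum_k \chi_k(y)c_{ik}$. Each term of $\mu(w_i(y))$ lifts over the ball of center $y$ and radius $\varepsilon$. For $p \in f^{-1}(y)$, let $\Phi_i(p,\mu)$ be the image of $p$ under the time-one flow of the lift of the constant vector $\mu(w_i(y))$. Since $f$ is proper, this is defined for all $\mu$ in a small ball $\gD$. It is smooth in $(p,\mu)$, and $\Phi_i(p,0) = p$. After shrinking $\gD$, the maps
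\begin{equation}\label{eq-charts}
f^{-1}(U_i') \times \gD \to X \times \gD, \qquad (p,\mu) \mapsto (\Phi_i(p,\mu),\mu)
\end{equation}
are therefore local diffeomorphisms.

On $U_i' \cap U_j'$ we have $w_j = w_i + c_{ji}$. As the lifts commute,
$$\Phi_j(p,\mu) = \tau_{ji}(\Phi_i(p,\mu),\mu),$$
where $\tau_{ji}(\cdot,\mu)$ is the time-one flow of the lift of $\mu(c_{ji})$. The map $\tau_{ji}$ is holomorphic in both variables. So the complex structures pulled back by the maps~\eqref{eq-charts} agree on overlaps. They define a complex structure on $X \times \gD$ for which the projection to $\gD$ is a deformation of $X$. Since $\mu$ commutes with $G$, the group $G$ permutes the maps~\eqref{eq-charts}, and hence acts holomorphically.

Finally, consider on $f^{-1}(U_i')$ the map
$$p \mapsto (1+\mu)x_i + \big(f(\Phi_i(p,\mu)) - x_i\big) \in A_\mu.$$
It is holomorphic for the new structure. With $y = f(p)$, its value is $(1+\mu)x_i + (y-x_i) + \mu(w_i(y))$. This does not depend on $i$, because $w_j - w_i = x_i - x_j$. We obtain a holomorphic map $X_\mu \to A_\mu$. Being homotopic to $f$, it induces an isomorphism on $H_1(\cdot,\bZ)$ modulo torsion, so it is the Albanese map.
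\end{proof}

\begin{cor}\label{cor-attain}
There are arbitrarily small $G$-equivariant deformations $X_\mu$ of $X$ such that $c(X_\mu) = c(R(X,G),J)$.
\end{cor}

\begin{proof}
Take $g$ as in Proposition~\ref{pro-lin}. By~\eqref{eq-inm}, we have $g^{-1} = 1+\mu$ with $\mu \in \fm_\bR$ small. The map $g$ identifies $A_\mu$ with $(V_\bR, gJg^{-1})/\Lambda$. We conclude by Proposition~\ref{pro-glue} and Corollary~\ref{cor-codim}.
\end{proof}

\section{The subtori in a family}\label{sec-fam}

Ramification divisors may appear or break up under specialization, so the algebra $R(X,G)$ need not be constant in a family. We prove that the number $c(R(X,G),J)$ is nevertheless constant.

\subsection{The very general fiber}\label{ssec-general}

Let $\cX \to \gD$ be a $G$-equivariant deformation over a small disc with coordinate $t$, whose fibers have maximal Albanese dimension. By Lemma~\ref{lem-Alb} there is a relative Albanese map $f : \cX \to \cA$. Here $A_t = \bC^q/\iota_t(\Lambda)$, where the $\bR$-linear isomorphism $\iota_t : V_\bR \to \bC^q$ depends holomorphically on $t$. Let $J_t$ be the induced complex structure on $V_\bR$. Each $\lambda \in V$ gives a holomorphic vertical vector field $v_\lambda := \iota_t(\lambda)$ on $\cA$. It defines a section $[v_\lambda]$ of
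$$\cN := \mathrm{coker}\big(df : T_{\cX/\gD} \to \cO_\cX^q\big).$$
The restriction of $\cN$ to a fiber is the sheaf $N$ of that fiber. Since $df$ is injective as a map of sheaves on $X_0$, the function $t$ is not a zero divisor on $\cN$.

Let $\fD(\cX)$ consist of $\cX$ and of the prime divisors of $\cX$ along which $df$ drops rank. After shrinking $\gD$, this set is finite. Each of its members surjects onto $\gD$. As in Section~\ref{sec-subtori}, $\Supp[v_\lambda]$ is a union of members of $\fD(\cX)$. For $\cD \in \fD(\cX)$, put
$$S_\cD := \{\lambda \in V \mid \cD \not\subset \Supp[v_\lambda]\}.$$
A desingularization of $\cD$ is a differentiable fiber bundle over the complement of a discrete subset of $\gD$, and the monodromy permutes the components of a fiber transitively. Hence their first homology groups all have the same image $B_\cD \subset V$.

For $t$ outside a countable set, the following two properties hold.
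\begin{enumerate}[a)]
\item The members of $\fD(X_t)$ are the components $E$ of the $\cD \cap X_t$. For such a component, $B_E = B_\cD$ and $S_E = S_\cD$.
\item Every subtorus of $A_t$ is $J_s$-stable for all $s \in \gD$. Every algebraic subquotient of $A_t$ is algebraic for all $J_s$.
\end{enumerate}
In a), only the last equality needs comment. For each $\lambda$, the sheaf $\cN/\cO_\cX[v_\lambda]$ is flat over $\gD$ outside a countable set. For $t$ outside this set, the support of $[v_\lambda]_{|X_t}$ is $\Supp[v_\lambda] \cap X_t$. As $V$ is countable, the equality follows. For b), the stability of a rational subspace under $J_s$ is a closed analytic condition on $s$. So is the condition that a rational alternating form be of type $(1,1)$, and a non-degenerate form of this type has constant signature.

We call such a $t$ \emph{very general}. In particular, $J_s \in R(X_t,G)_\bR$ for all $s$ when $t$ is very general.

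\begin{lem}\label{lem-span}
For $\cD \in \fD(\cX)$, the components $E$ of $\cD \cap X_0$ belong to $\fD(X_0)$, and $B_\cD$ is the sum of the corresponding $B_E$.
\end{lem}

\begin{proof}
The first assertion is clear. By b) we can form the family of quotient tori $\cA/B_\cD$. The image of $\cD$ in it is irreducible and has finite general fiber over $\gD$, so it is a curve. Its fiber over $0$ is then finite, which gives $B_E \subset B_\cD$.

Conversely, let $W$ be the sum of the $B_E$. The continuous map from $\cX$ to the real torus $V_\bR/(W_\bR+\Lambda)$ sends $\cD \cap X_0$ to a finite set. For small $t$ it sends $\cD \cap X_t$ into a disjoint union of balls, so it vanishes on $H_1(\cD \cap X_t,\bQ)$. Hence $B_\cD \subset W$.
\end{proof}

\subsection{Persistence of translations}

\begin{lem}\label{lem-persist}
Let $S \subset A_0$ be a subtorus. Let $\Sigma \subset A_0$ be a closed analytic subset whose intersection with each translate of $S$ is empty or has codimension at least $2$ in that translate. Assume that all vectors of $S_\bR$ lift on $U := X_0 \setminus f^{-1}(\Sigma)$. Then for each $\lambda$ in the rational subspace $S \subset V$, the section $[v_\lambda]$ of $\cN$ vanishes in a neighborhood of $U$ in $\cX$.
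\end{lem}

Note that $S$ is not assumed to remain a complex subtorus of $A_t$.

\begin{proof}
The local flows of the lifts of $S_\bR$ cover translations, so they act on $N = \cN/t\cN$. We first show that \emph{every section $\nu \in H^0(U,N)$ is invariant under these flows}.

Fix $p \in U$ and let $O := \{ s \in S_\bR \mid f(p)+s \notin \Sigma\}$. This is the complement of an analytic subset of codimension at least $2$ in a complex vector space, so it is simply connected. The lifts commute and $f$ is proper. Integrating them along paths in $O$, we get for each $s \in O$ a biholomorphism $\phi_s$, defined near $f^{-1}(f(p))$ in $X_0$, which covers the translation by $s$. It depends holomorphically on $s$.

For $\lambda \in \Lambda \cap S$ we have $\phi_{s+\lambda} = \phi_s\phi_\lambda$, and $\phi_\lambda$ preserves each fiber of $f$. If $e$ is the degree of $X_0 \to f(X_0)$, it follows that $\phi_\lambda = \Id$ for all $\lambda$ in the lattice $\Lambda' := e!\,(\Lambda \cap S)$.

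Let $I_p$ be the maximal ideal at $p$. For each $r$, the map $s \mapsto \phi_s^*\nu$ from $O$ to the finite-dimensional space $N_p/I_p^rN_p$ is holomorphic and $\Lambda'$-periodic. By Hartogs' theorem it extends to $S_\bR$, so it is constant. By Krull's theorem, $\phi_s^*\nu = \nu$ in $N_p$.

Now fix $\lambda \in \Lambda'$. We prove by induction on $k$ that $[v_\lambda] \in t^k\cN$ at each point of $U$. By Krull's theorem this will prove the lemma. The case $k=1$ is the hypothesis. Assume the statement for some $k \ge 1$, and let $\nu \in H^0(U,N)$ be the restriction of $t^{-k}[v_\lambda]$. We must show that $\nu = 0$.

Each orbit of the local flows in $U$ contains a point $p$ such that the real circle $f(p) + \bR\lambda$ avoids $\Sigma$. Since $\nu$ is invariant, it is enough to show that its germ at such a point vanishes. The set $\{\phi_{\theta\lambda}(p) \mid \theta \in \bR\}$ is an embedded circle. Like every compact totally real submanifold, it has arbitrarily small Stein neighborhoods in $\cX$. On such a neighborhood, Cartan's Theorem B gives a holomorphic map $h$ to $\bC^q$ and a holomorphic vertical vector field $w$ such that
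$$df(w) = v_\lambda - t^k h.$$
On $X_0$, the map $h$ represents $\nu$, and $w$ is the lift of $\lambda$.

Let $\psi_\theta$ be the flow of $w$. For real $\theta \in [0,1]$ it is defined near $p$ in $\cX$, and it restricts to $\phi_{\theta\lambda}$ on $X_0$. Since $\iota_t(\lambda)$ is a period of $A_t$ for every $t$, integration gives
\begin{equation}\label{eq-return}
f \circ \psi_1 = f - t^k \bar h, \qquad \text{where } \bar h := \int_0^1 h \circ \psi_\theta \, d\theta.
\end{equation}
The map $\psi_1$ is the identity on $X_0$. So in local coordinates $\psi_1(z,t) = (z + t^l\xi(z,t),t)$ for some $l \ge 1$, and
$$f \circ \psi_1 \equiv f + t^l\, df(\xi) \pmod{t^{l+1}}.$$
If $l < k$, then~\eqref{eq-return} shows that $df(\xi)$ vanishes on $X_0$. So does $\xi$, and we can increase $l$. We may thus take $l = k$, and then $\bar h = -df(\xi)$ on $X_0$. Hence the class of $\bar h$ in $N_p$ is zero.

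On the other hand, in each $N_p/I_p^rN_p$ this class equals $\int_0^1 \phi_{\theta\lambda}^*\nu \, d\theta = \nu$. Therefore $\nu$ vanishes at $p$.
\end{proof}

\subsection{Deformation invariance}

\begin{thm}\label{thm-invariance}
The integer $c(R(X,G),J)$ is constant in every $G$-equivariant deformation of a manifold of maximal Albanese dimension.
\end{thm}

\begin{proof}
In the setting of Section~\ref{ssec-general}, let $t$ be very general, and write $R_0 := R(X_0,G)$ and $R_t := R(X_t,G)$. It suffices to prove that $c(R_0,J_0) = c(R_t,J_t)$, because any disc is covered by such small discs, and two overlapping ones have a very general point in common. We have $c(R_t,J_t) = c(R_t,J_0)$, since all the $J_s$ lie in $(R_t)_\bR$. By Corollary~\ref{cor-compare}, it remains to prove that
$$\fb(R_t,J_0) \subset R_0 \quad \text{and} \quad \fb(R_0,J_0) \subset R_t.$$
The elements of both ideals commute with $G$, so we only have to check that they preserve the subtori.

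Let $u \in \fb(R_t,J_0)$. By a), b) and Proposition~\ref{pro-subtori}, each $B_\cD/S_\cD$ is algebraic for $J_0$. So $uB_\cD \subset S_\cD$. Let $E \in \fD(X_0)$ and $\lambda \in uB_E$. For every $\cD$ containing $E$ we have $B_E \subset B_\cD$, by Lemma~\ref{lem-span} or because $B_\cX = V$. Hence $\lambda \in S_\cD$. It follows that $\Supp[v_\lambda]$ is a union of divisors which do not contain $E$, so $\lambda \in S_E$. Thus $uB_E \subset S_E$, and $u \in R_0$.

For the second inclusion, write $\fb := \fb(R_0,J_0)$. Let $\cD \in \fD(\cX)$, let $E$ be a component of $\cD \cap X_0$, and put
$$S := \fb B_E, \qquad \Sigma := \bigcup_{E' \in \fD(X_0),\ S \not\subset B_{E'}} f(E').$$
We check the hypotheses of Lemma~\ref{lem-persist}. If $S \not\subset B_{E'}$, then $S/(S \cap B_{E'})$ is a non-zero quotient of the $R_0$-module $\fb B_E$. By Lemma~\ref{lem-ideal} it has dimension at least $2$. So $\Sigma$ meets the translates of $S$ in codimension at least $2$. If instead $S \subset B_{E'}$, then
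$$S = \fb S \subset \fb B_{E'} \subset S_{E'}$$
by Lemma~\ref{lem-ideal} and~\eqref{eq-inm}. Hence, by~\eqref{eq-lift}, all vectors of $S_\bR$ lift on $U = X_0 \setminus f^{-1}(\Sigma)$.

Moreover $E$ meets $U$, since $f(E) \subset f(E')$ implies $S \subset B_E \subset B_{E'}$. By Lemma~\ref{lem-persist}, for each $\lambda \in S$ the section $[v_\lambda]$ vanishes near a point of $\cD$. This means that $\fb B_E \subset S_\cD$. Summing over the components $E$ and using Lemma~\ref{lem-span}, we get $\fb B_\cD \subset S_\cD$. By a), $\fb \subset R_t$.
\end{proof}

\section{Algebraic approximations in maximal Albanese dimension}\label{sec-concl}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm-dim}]
Passing to a Galois closure, write $X = \wt X/G$, where $\wt X$ has maximal Albanese dimension and $G$ acts freely. Put $c_0 := c(R(\wt X,G),J)$. A deformation of $X$ over a disc lifts to a $G$-equivariant deformation of $\wt X$, and finite covers preserve the algebraic dimension. If $X'$ is deformation equivalent to $X$, then Corollary~\ref{cor-codim} and Theorem~\ref{thm-invariance} give $c(X') \ge c_0$. By Corollary~\ref{cor-attain} and Theorem~\ref{thm-invariance}, every such $X'$ has arbitrarily small deformations with $c = c_0$. Hence $a_{\max} = \dim X - c_0$. The Kuranishi family of $X$ is complete at all points near the origin~\cite{Kur}, so the density follows.

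Suppose now that $G$ is trivial. The complex structures for which all the $B_E$ and $S_E$ are subtori are those in $R(X)_\bR$. Those joined to $J$ by a deformation are conjugate to $J$ in $R(X)_\bR$. Conversely, the minimum $c_0$ is attained in the family $(A_\mu)$, along which these subtori persist. So $c_0 = \dim A - \max a(A')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Clearly i) implies ii). The existence of a Moishezon manifold in the deformation class means that $a_{\max} = \dim X$, and by Theorem~\ref{thm-dim} this is equivalent to iii). When it holds, the same theorem gives arbitrarily small Moishezon deformations of $X$. They are Kähler by the stability theorem of Kodaira and Spencer, hence projective by Moishezon's theorem.
\end{proof}

\subsection{The reflex field}

Let $\Qcm \subset \bC$ be the union of all CM fields. It is Galois over $\bQ$, and the number fields it contains are exactly the totally real fields and the CM fields. The next proof applies to any pair $(R,J)$ as in Section~\ref{sec-def}, with the conditions of Theorem~\ref{thm-main} replaced by $c(R,J) = 0$.

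\begin{proof}[Proof of Proposition~\ref{pro-reflex}]
Let $M$ be a composition factor of $V$, and let $K$ be the center of $\End_R(M)$. Conjugating $J$ in $R_\bR$ does not change the complex traces of the elements of $K$. If $c(R,J) = 0$, we may therefore assume that $M$ is an abelian variety. By Albert's theorem, its endomorphism algebra is a product of simple algebras whose centers are totally real or CM. The trace of an endomorphism on the Lie algebra is a sum of conjugates of its reduced traces, so it lies in $\Qcm$.

Conversely, assume that $\End_R(M) = K$ and that the traces lie in $\Qcm$. Put $m := \dim_K M$. For $\sigma : K \to \bC$, let $n_\sigma$ be the multiplicity of $\sigma$ in $(M_\bR,J)$, so that $n_\sigma + n_{\bar\sigma} = m$. The function $\sum n_\sigma\sigma$ takes values in $\Qcm$. By the independence of characters, $n_\sigma$ is constant on the orbits of $\mathrm{Aut}(\bC/\Qcm)$. Since $\Qcm$ is Galois over $\bQ$, this means that $n_\sigma$ depends only on the restriction of $\sigma$ to $K_0$, the largest subfield of $K$ which is totally real or CM.

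If $K_0$ is totally real, then $n_\sigma = m/2$ for all $\sigma$. Let $M_0$ be the abelian variety $(K_0 \otimes \bQ(i))^{m/2}$, with complex structure given by $i$. If $K_0$ is CM, choose $m$ CM types of $K_0$ such that each $\sigma_{|K_0}$ occurs in exactly $n_\sigma$ of them. Let $M_0$ be the product of the corresponding abelian varieties.

In both cases, $M_0 \otimes_{K_0} K$ is an abelian variety on which $K$ acts with multiplicities $n_\sigma$. So $M_\bR$ has an algebraic $K$-linear complex structure with the same multiplicities as $J$. The two structures are conjugate under $\End_K(M)_\bR^\times$, which is the image of $R_\bR^\times$. Hence all the $d_k$ in Proposition~\ref{pro-lin} vanish, and $c(R,J) = 0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-three}]
Let $L'$ and $J_1 \in L'_\bR$ be as in the proof of Proposition~\ref{pro-lin}. Let $e \in L'$ be the central idempotent which projects onto the non-algebraic simple factors. Then $((1-e)V,J_1)$ is algebraic. By Proposition~\ref{pro-subtori} we have $eB_E = eS_E$ for all $E$, and in particular $eS_X = eV$.

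Let $R'$ be the algebra of endomorphisms of $eV$ which preserve $eB_E$ for each ramification divisor $E$. Then $eJ_1 \in R'_\bR$, and the extensions by zero of the elements of $R'$ belong to $R(X)$. A vector space with at most three subspaces is a representation of a Dynkin quiver, and by Gabriel's theorem~\cite{Gab} the indecomposable ones have endomorphism ring $\bQ$. So the simple $R'$-modules have endomorphism ring $\bQ$. By the proof of Proposition~\ref{pro-reflex}, $c(R',eJ_1) = 0$. Therefore $c(R(X),J) = 0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-diffeo}]
We use Voisin's four subtori~\cite{Voi}, with two different complex structures. Let $K = \bQ(\vartheta)$, where $\vartheta^4 - 2\vartheta^2+5 = 0$. The roots of this polynomial are $\pm s$ and $\pm\bar s$, where $s^2 = 1+2i$. Let $T_1$ and $T_2$ be the real torus $K_\bR/\bZ[\vartheta]$, with the complex structures given by the isomorphisms $K_\bR \simeq \bC^2$ which send $\vartheta$ to $(s,-s)$ and to $(s,-\bar s)$ respectively. Let $C_1$ be an elliptic curve and $C_2$ its complex conjugate.

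In $T_j \times T_j$, let $Z_1,\dots,Z_4$ be the two factors, the diagonal, and the graph of $\vartheta$. Choose distinct points $p_1,\dots,p_4$ of the real torus underlying $C_j$. Let $X_j$ be the blow-up of $T_j \times T_j \times C_j$ along the disjoint submanifolds $Z_k \times \{p_k\}$.

The complex structure of $T_1$ is multiplication by $(\vartheta^2-1)/2 \in K$. So $T_1$ is isogenous to $(\bC/\bZ[i])^2$, and $X_1$ is projective.

The diffeomorphism type of a blow-up depends only on the real submanifold and on the homotopy class of the complex structure of its normal bundle (\emph{cf.}~\cite{McD}). Here the real submanifolds are the same for $j = 1,2$. Their normal bundles are trivial with fiber $K_\bR \oplus \bR^2 \simeq \bC^3$. The two complex structures on this fiber differ by the conjugation of two coordinates, so they define the same orientation and are homotopic. Hence $X_2$ is diffeomorphic to $X_1$.

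For the four exceptional divisors of $X_2$ we have $B_E = S_E = Z_k$. The algebra $R(X_2)$ acts on $H_1(Z_1,\bQ) = K$ through the commutant of $\vartheta$, which is $K$. So $Z_1$ is a simple submodule with endomorphism field $K$, and $F(X_2)$ contains $s - \bar s$. Now $(s-\bar s)^2 = 2-2\sqrt5$ is negative, while its conjugate $2+2\sqrt5$ is positive. Thus $s-\bar s$ has both real and non-real conjugates, and does not lie in $\Qcm$. We conclude by Proposition~\ref{pro-reflex}.
\end{proof}

\subsection{Comparison with Voisin's obstruction}

The obstruction in~\cite{Voi} comes from Hodge structures on the algebra $H^*(X,\bQ)$, that is, from Hodge structures on its graded pieces which are compatible with the cup product. For manifolds of the kind considered there, it has the following converse.

\begin{cor}
Let $X$ be a compact Kähler manifold bimeromorphic to a torus $A$. Assume that $S_E = B_E$ for all $E$, which is automatic if $A$ has no non-zero algebraic subquotient. Then $X$ has an algebraic approximation if and only if the Hodge structure on the algebra $H^*(X,\bQ)$ can be deformed to one for which $H^1(X,\bQ)$ is polarizable.
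\end{cor}

\begin{proof}
The condition is clearly necessary. Let $D$ be the union of the ramification divisors $E$, which is the exceptional locus of $f$. As $f(D)$ has codimension at least $2$, we have $H^k(A) \simeq H^k(X \setminus D)$ for $k \le 2$. So $H^2(X,\bC) = f^*H^2(A,\bC) \oplus \bigoplus_E \bC[E]$, and $H^3_D(X,\bC) \to H^3(X,\bC)$ is injective.

Let $\alpha \in H^1(X,\bC)$ be non-zero. Applying $f_*$, and then restricting to the smooth locus of $D$, we see that $\alpha \smile (f^*\beta + \sum c_E[E]) = 0$ if and only if $\alpha \wedge \beta = 0$ and $c_E\,\alpha_{|B_E} = 0$ for all $E$. Hence
$$\dim\ker\big(\alpha : H^2(X,\bC) \to H^3(X,\bC)\big) = 2\dim A - 1 + \#\{E \mid \alpha_{|B_E} = 0\}.$$
This function of $\alpha$ determines the subspaces $B_E \ne V$.

We finish as in Deligne's argument in~\cite{Voi}. A Hodge structure on the algebra gives an action of the circle by algebra automorphisms. This action preserves the function above, and since the circle is connected it preserves each $B_{E,\bR}$. So the $B_E$ remain subtori along any deformation of the Hodge structure, and condition iii) of Theorem~\ref{thm-main} holds.
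\end{proof}

\end{document}
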